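\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\bB}{\mathbf B}
\newcommand{\caO}{\mathcal O}
\newcommand{\caN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\zb}{\zeta^{\mathrm b}}
\newcommand{\ze}{\zeta^{\mathrm e}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
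\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\Large\bf Universality of Parametric Level Correlations for Real Wigner Matrices with Deterministic Perturbations
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{8mm}

\begin{center}
\begin{minipage}{0.9\textwidth}\small
We study the joint law of the spectra of $W+\tau B_1,\dots,W+\tau B_k$, where $W$ is a real symmetric $N\times N$ Wigner matrix and $B_1,\dots,B_k$ are bounded, traceless, deterministic symmetric matrices. The strength $\tau$ is critical: $\tau=N^{-1/2}$ in the bulk and $\tau=N^{-1/6}$ at the edge. In both regimes we prove that the joint local statistics agree, up to an error $N^{-c}$, with those of a Gaussian model that depends only on the Gram matrix $N^{-1}\Tr B_lB_{l'}$. This confirms the parametric universality predicted by Simons and Altshuler for real Wigner matrices, including random sign matrices. Universality of the level curvature follows.
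\end{minipage}
\end{center}

\vspace{5mm}

\section{Introduction}

The energy levels of a complex quantum system move when an external parameter, such as a field or the shape of the sample, is varied. At each fixed value of the parameter the levels are expected to obey Wigner-Dyson statistics. In 1993 Simons and Altshuler~\cite{SA1,SA2} predicted that their motion is universal too: after the energy and the parameter are rescaled, the correlations between the spectra at different parameter values depend only on the symmetry class. A special case is the universal law of the level curvature proposed by Zakrzewski and Delande~\cite{ZD}. The physics literature is reviewed in~\cite{GMW}.

The basic random matrix model for this question is the family
\begin{align}\label{model}
H_l=W+\tau B_l\,,\qquad\qquad (l=1,\dots,k)\,,
\end{align}
where $W$ is an $N\times N$ Wigner matrix and the $B_l$ are deterministic, for instance $B_l=x_lA$. The levels move relative to each other by about one spacing when $\tau=N^{-1/2}$ in the bulk, and when $\tau=N^{-1/6}$ at the edge. All the randomness in~\eqref{model} comes from $W$, whose law is not rotation invariant. The prediction is that the $B_l$ nevertheless act like Gaussian matrices independent of $W$.

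We prove this prediction in the real symmetric class. For bounded traceless $B_l$, the law of $W$ and the structure of the $B_l$ enter the joint local statistics, after centering, only through
\begin{align}\label{gram}
q_{ll'}:=N^{-1}\Tr B_lB_{l'}\,.
\end{align}
This holds
\begin{itemize}
\item[(1)] around every fixed index in the bulk (Theorem~\ref{thm bulk}), and
\item[(2)] for the largest eigenvalues (Theorem~\ref{thm edge}).
\end{itemize}
The entries of $W$ need neither a density nor Gaussian third and fourth moments, and the $B_l$ need not commute.

We next describe what was known. For a single matrix, $k=1$, gap universality of Wigner matrices was proved in~\cite{EY}. Deformed Wigner matrices were treated in~\cite{LSSY} in the bulk and in~\cite{LS1,KY,AEKS} at the edge. Parametric correlations of unitarily invariant ensembles under a fixed perturbation were computed in~\cite{SS}. When the perturbation is itself a random matrix with independent entries, critical-scale limit theorems are available at the edge~\cite{So} and for the orthogonal-unitary crossover~\cite{MP}.

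For Wigner matrices with deterministic perturbations, the closest results lie on the two sides of the critical scale. Cipolloni, Erd\H{o}s and Schr\"oder proved that the first derivative of a bulk eigenvalue of $W+xA$ is asymptotically Gaussian~\cite{CES3}. They also proved that the gaps of $W+xA$ and $W+x'A$ are asymptotically independent when $|x-x'|\ge N^{-\epsilon}$~\cite{CES4}. Decorrelation of bulk eigenvectors above the critical scale is shown in~\cite{CEHK}, and an analogous transition for the largest eigenvalues of minors is located in~\cite{BCEHK}. To our knowledge, the joint law of~\eqref{model} at the critical scale had not been determined for non-Gaussian Wigner matrices.

The two regimes require different proofs. At the edge we use the Green function flow technique of Lee and Schnelli~\cite{LS1,LS2}, in which the deterministic data are deformed continuously, the centering follows the edge, and sum rules cancel the leading terms. Here the whole family $(B_l)$ is rotated into a sample of the Gaussian family, and the sum rule is the conservation of~\eqref{gram}.

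In the bulk such an expansion has no small parameter. We add a small Gaussian component to $W$ and show that $N^{1/100}$ neighbouring eigenvectors can then be rotated among themselves at a small cost in total variation. This makes the central block of each $B_l$, written in the eigenbasis, Gaussian. A Schur complement argument shows that all other levels produce only a deterministic shift. Local rotation invariance was used as a heuristic principle by Foini and Kurchan~\cite{FK}; for recent results on the joint law of eigenvector entries see~\cite{BL,Os}. Our main inputs in the bulk are the multi-resolvent local laws of~\cite{CES2} and the relaxation estimate of~\cite{Bo}.

Section~2 contains the model and the results, and Section~3 the estimates that we quote. In Section~4 the theorems are deduced from four comparison estimates. These are proved in Section~5 for the edge and in Section~6 for the bulk. Three lemmas of Section~6 are proved in Appendices A--C.

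\section{Definitions and Main Results}

\subsection{Wigner matrix with deterministic perturbations}

We write $\av{A}:=N^{-1}\Tr A$, and $\lambda_1(A)\le\dots\le\lambda_N(A)$ for the eigenvalues of a symmetric matrix $A$.

\begin{definition}\label{def wigner}
A Wigner matrix is a real symmetric $N\times N$ matrix $W$ whose entries $(W_{ab})_{a\le b}$ are independent and centered, with $\E W_{ab}^2=(1+\delta_{ab})/N$. The off-diagonal entries are identically distributed, and so are the diagonal entries. For some fixed $\vartheta>0$,
\begin{align*}
\p(|\sqrt NW_{ab}|>x)\le\vartheta^{-1}\exp(-x^\vartheta)\,,\qquad\qquad(x>0)\,.
\end{align*}
The Gaussian case is the GOE. The letter $V$ denotes a GOE matrix independent of everything else.
\end{definition}

\begin{assumption}\label{ass B}
The family $\bB=(B_1,\dots,B_k)$ consists of deterministic real symmetric $N\times N$ matrices with $\av{B_l}=0$ and $\|B_l\|\le C_0$. Here $k$ and $C_0$ are fixed.
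\end{assumption}

A nonzero trace would only translate the spectrum. The Gram matrix $q=(\av{B_lB_{l'}})$ may be degenerate and may depend on $N$.

\subsection{Gaussian model and spectral edge}

Let $V_1,\dots,V_k$ be independent GOE matrices and set
\begin{align*}
\Gamma_l:=\sum_{l'}(q^{1/2})_{ll'}V_{l'}\,.
\end{align*}
The Gaussian model associated with~\eqref{model} is $(V+\tau\Gamma_l)_{l\le k}$. Its law depends on $\bB$ only through $q$.

For $\tau=N^{-1/6}$, the upper edge of the deformed semicircle law of $W+\tau B$ is
\begin{align}\label{edge}
L(B):=\min_{\omega\ge1/2}\big(\omega+\av{(\omega-\tau B)^{-1}}\big)\,.
\end{align}
Expanding in $\tau$, the minimizer is $1+O(\tau^2)$ and
\begin{align}\label{edge expansion}
L(B)=2+\tau^2\av{B^2}+\tau^3\av{B^3}+\tau^4\big(\av{B^4}-\tfrac94\av{B^2}^2\big)+O(\tau^5)\,.
\end{align}

\subsection{Main results}

Fix $\alpha\in(0,1/2)$ and a positive integer $J$. Below, ``large $N$'' means $N\ge N_0(\alpha,J,k,C_0,\vartheta)$, and $\|F\|_{C^4}$ is the largest supremum norm of the derivatives of $F$ of orders $0,\dots,4$.

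For an index $i\in[\alpha N,(1-\alpha)N]$, and for $l\le k$ and $|j|\le J$, define
\begin{align*}
\zb_{lj}(W,\bB)&:=N\big(\lambda_{i+j}(W+N^{-1/2}B_l)-\lambda_i(W)\big)\,,\\
\widehat\zeta^{\,\mathrm b}_{lj}&:=N\big(\lambda_{i+j}(V+N^{-1/2}\Gamma_l)-\lambda_i(V)\big)\,.
\end{align*}

\begin{theorem}[Bulk]\label{thm bulk}
Let $W$ be a Wigner matrix and let $\bB$ satisfy Assumption~\ref{ass B}. There is an absolute constant $c>0$ such that, for large $N$, all $i\in[\alpha N,(1-\alpha)N]$ and all $F\in C^4(\R^{k(2J+1)})$,
\begin{align*}
\big|\E F(\zb(W,\bB))-\E F(\widehat\zeta^{\,\mathrm b})\big|\le N^{-c}\|F\|_{C^4}\,.
\end{align*}
\end{theorem}

For $l\le k$ and $1\le j\le J$, define
\begin{align*}
\ze_{lj}(W,\bB)&:=N^{2/3}\big(\lambda_{N+1-j}(W+N^{-1/6}B_l)-L(B_l)\big)\,,\\
\widehat\zeta^{\,\mathrm e}_{lj}&:=N^{2/3}\big(\lambda_{N+1-j}(V+N^{-1/6}\Gamma_l)-2(1+N^{-1/3}q_{ll})^{1/2}\big)\,.
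\end{align*}
Inequalities between vectors are understood componentwise.

\begin{theorem}[Edge]\label{thm edge}
Let $W$ be a Wigner matrix and let $\bB$ satisfy Assumption~\ref{ass B}. There is an absolute constant $c>0$ such that, for large $N$ and all $s\in\R^{kJ}$,
\begin{align*}
\p(\widehat\zeta^{\,\mathrm e}\le s-N^{-c})-N^{-c}\le\p(\ze(W,\bB)\le s)\le\p(\widehat\zeta^{\,\mathrm e}\le s+N^{-c})+N^{-c}\,.
\end{align*}
\end{theorem}

\begin{remark}
By~\eqref{edge expansion}, $\av{B_l^3}$ and $\av{B_l^4}$ are visible on the scale $N^{-2/3}$. Theorem~\ref{thm edge} shows that they affect only the centering.
\end{remark}

\begin{remark}
The bound on $\|B_l\|$ excludes strong perturbations of finite rank, for which different laws are predicted~\cite{MSS}. We do not treat complex Wigner matrices, or indices between the bulk and the edge. The theorems compare two models at the same $N$; we do not construct the limit of the Gaussian model.
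\end{remark}

\subsection{Applications}

The matrices $(1+\tau^2q_{ll})^{-1/2}(V+\tau\Gamma_l)$, $l=1,2$, are GOE matrices whose entries have correlation $\mathrm e^{-t/2}$, where
\begin{align*}
t=\tau^2\av{(B_1-B_2)^2}+O(\tau^4)\,.
\end{align*}
Hence, after centering, the local spectra of $H_1$ and $H_2$ are asymptotically distributed as stationary Dyson Brownian motion~\cite{Dy} at times $0$ and $t$. This is the two-point form of the prediction of~\cite{SA1,SA2}.

For the second application, let $A$ satisfy Assumption~\ref{ass B} with $\av{A^2}=1$, and let $i\in[\alpha N,(1-\alpha)N]$. The level velocity $v$ and the level curvature $\kappa$ are the first and second derivatives of $x\mapsto N\lambda_i(W+xN^{-1/2}A)$ at $x=0$. We set them to zero if $\lambda_i(W)$ is not simple. Define $\widehat v$ and $\widehat\kappa$ in the same way from $V+xN^{-1/2}V_1$.

\begin{corollary}\label{cor curvature}
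There is an absolute constant $c>0$ such that, for large $N$ and all $f\in C^4(\R^2)$,
\begin{align*}
|\E f(v,\kappa)-\E f(\widehat v,\widehat\kappa)|\le N^{-c}\|f\|_{C^4}\,.
\end{align*}
\end{corollary}

The Gaussian model in the corollary is the one for which the Zakrzewski-Delande formula was derived in~\cite{vO,FS}.

\section{Preliminaries}

\subsection{Notations}

An event holds with high probability if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$, or $X=\caO(Y)$, if for every $\epsilon>0$ the bound $|X|\le N^\epsilon Y$ holds with high probability, uniformly in the parameters involved. All variables whose expectations we take have second moments bounded by a power of $N$, so such bounds pass to expectations up to an error $O(N^{-D})$.

Let $m_{\mathrm{sc}}$ be the Stieltjes transform of the semicircle law $\rho_{\mathrm{sc}}$ on $[-2,2]$, and let $\gamma_j$ be its $j/N$-quantile. The Hilbert-Schmidt norm $\|\cdot\|_\HS$ is not normalized. We set $\Delta^{ab}:=e_ae_b^T+e_be_a^T$ for $a\ne b$ and $\Delta^{aa}:=e_ae_a^T$, and write $\partial_{ab}$ for the derivative in the direction $\Delta^{ab}$. Finally, $K:\R\to[0,1]$ is a fixed smooth function with $K=1$ on $(-\infty,-2/3]$ and $K=0$ on $[-1/3,\infty)$.

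\subsection{Local laws}

In the next two lemmas, $G(z)=(W-z)^{-1}$ and $u_1,\dots,u_N$ are the normalized eigenvectors of a Wigner matrix $W$. All spectral parameters satisfy $|\re z|\le2$ and $N^{-1+c}\le|\im z|\le1$ for some fixed $c>0$, and $\eta$ is the smallest $|\im z|$ that occurs. By a net argument the bounds hold simultaneously for all such parameters.

\begin{lemma}[\cite{EYY,BEKYY}]\label{lem local}
For deterministic unit vectors $x,y$,
\begin{align*}
\av{G}-m_{\mathrm{sc}}\prec(N\eta)^{-1}\,,\qquad x^T(G-m_{\mathrm{sc}})y\prec(N\eta)^{-1/2}\,.
\end{align*}
Moreover, $\|u_j\|_\infty\prec N^{-1/2}$ and $\lambda_j(W)-\gamma_j\prec N^{-2/3}\min(j,N+1-j)^{-1/3}$ for all $j$.
\end{lemma}

\begin{lemma}[\cite{CES1,CES2}]\label{lem multi}
Let $A,A'$ be deterministic, traceless and of bounded norm. Write $G_j=G(z_j)$. For every fixed integer $p\ge1$,
\begin{gather*}
\av{GA}\prec N^{-1}\eta^{-1/2}\,,\qquad\av{G_1A\cdots G_{2p}A}\prec\eta^{1-p}\,,\\
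\av{G_1AG_2A'}=m_{\mathrm{sc}}(z_1)m_{\mathrm{sc}}(z_2)\av{AA'}+\caO((N\eta)^{-1})\,.
\end{gather*}
Moreover, $\max_{j,j'}|u_j^TAu_{j'}|\prec N^{-1/2}$.
\end{lemma}

At the edge we use the parameters
\begin{align}\label{edge parameters}
\tau=N^{-1/6}\,,\quad\delta=\tfrac1{100}\,,\quad x_*=N^{-2/3+\delta}\,,\quad\eta=N^{-2/3-4\delta}\,,\quad\Psi=(N\eta)^{-1}\,.
\end{align}
For $B$ as in Assumption~\ref{ass B}, let $\omega$ be the minimizer in~\eqref{edge} and put $M:=(\tau B-\omega)^{-1}$. This matrix is real, and
\begin{align}\label{M facts}
\av{M^2}=1\,,\qquad L(B)=\omega-\av M\,,\qquad\|M+1+\tau B\|=O(\tau^2)\,.
\end{align}

\begin{lemma}[\cite{KY,HKR,AEKS}]\label{lem edge law}
Let $H=W+\tau B$ and $z=L(B)+x+\ii\eta$ with $|x|\le x_*$. For deterministic unit vectors $v,v'$,
\begin{align}\label{edge law}
v^T\big((H-z)^{-1}-M\big)v'\prec\Psi\,.
\end{align}
Moreover, $\lambda_{N+1-j}(H)-L(B)\prec N^{-2/3}$ for $j\le J$, and
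\begin{align*}
L(B)-\lambda_{N+1-j}(H)\ge c(j/N)^{2/3}-\caO(N^{-2/3})\,,\qquad\qquad(1\le j\le N)\,.
\end{align*}
\end{lemma}

This is the isotropic local law, together with rigidity, at a regular edge of a deformed Wigner matrix. The edge is regular uniformly in $N$, because the function minimized in~\eqref{edge} is a uniformly small analytic perturbation of $\omega+\omega^{-1}$ on $|\omega|\ge1/2$. In particular, the deterministic approximation of the resolvent at $z$ differs from $M$ by $O(|z-L(B)|^{1/2})=O(\Psi)$ in norm, so we may use $M$ in~\eqref{edge law}.

\subsection{Interpolation with the GOE}

For $\theta\in[0,\pi/2]$ set
\begin{align*}
W_\theta:=\cos\theta\,W+\sin\theta\,V\,,\qquad R_\theta:=\partial_\theta W_\theta=-\sin\theta\,W+\cos\theta\,V\,.
\end{align*}
Each $W_\theta$ is a Wigner matrix, with constants uniform in $\theta$.

\begin{lemma}[Corollary 3.2 in~\cite{Bo}]\label{lem coupling}
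Let $N^{-1+c}\le\sin^2\theta\le1/2$. The eigenvalues $\lambda_j$ of $W_\theta$ can be coupled with the eigenvalues $\mu_j$ of a GOE matrix so that, for $j\in[\alpha N/2,(1-\alpha/2)N]$,
\begin{align*}
(\lambda_{j+1}-\lambda_j)-(\mu_{j+1}-\mu_j)\prec(N\sin\theta)^{-2}\,.
\end{align*}
\end{lemma}

In~\cite{Bo} the variances in a row sum to $1$ instead of $1+1/N$. Passing to that normalization multiplies the time and the gaps by $1+O(1/N)$, which does not affect the bound.

Fix $a\le b$ and write $w=(W_\theta)_{ab}$, $r=(R_\theta)_{ab}$. Then $\E r=\E rw=0$, while
\begin{align*}
\kappa_{ab}:=\E rw^2=-\sin\theta\cos^2\theta\,\E W_{ab}^3=O(N^{-3/2}\sin\theta)
\end{align*}
takes the same value for all $a<b$. If $f$ is a random $C^3$ function independent of $(w,r)$, Taylor's formula at $0$, applied to $f$ and to $f''$, gives
\begin{align}\label{taylor}
\E\,rf(w)=\frac{\kappa_{ab}}2\E f''(w)+O\Big(\E\Big[\big(|r||w|^3+N^{-3/2}|w|\big)\sup_{|y|\le|w|}|f'''(y)|\Big]\Big)\,.
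\end{align}
Suppose that $\partial_{ab}^4\Phi\prec\Lambda$ for a deterministic $\Lambda\ge N^{-1}$, uniformly over the replacements of $w$ by $y$ with $|y|\le|w|$. Then~\eqref{taylor} yields
\begin{align}\label{flow}
\frac{\dd}{\dd\theta}\E\Phi(W_\theta)=\frac12\sum_{a\le b}\kappa_{ab}\,\E\,\partial_{ab}^3\Phi(W_\theta)+\caO(\Lambda)\,.
\end{align}
These replacements are harmless. If the entries of a resolvent $G$ are $\caO(N^{1/4})$, the Woodbury formula shows that the modified resolvent is
\begin{align}\label{woodbury}
G+\sum_{p,p'\in\{a,b\}}c_{pp'}\,Ge_pe_{p'}^TG\,,\qquad c_{pp'}\prec N^{-1/2}\,.
\end{align}

\section{Comparison Estimates and Proof of the Main Results}

Both theorems compare $\bB$ with a frozen sample of the Gaussian family. Put $B_l':=\Gamma_l-\av{\Gamma_l}$. By standard GOE estimates, $\bB'$ satisfies Assumption~\ref{ass B} with high probability, with $C_0$ replaced by $3C_0$, and
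\begin{gather}\label{gaussian sample}
\av{\Gamma_l}\prec N^{-1}\,,\qquad\av{B_l'B_{l'}'}-q_{ll'}\prec N^{-1}\,,\qquad\av{B_lB_{l'}'}\prec N^{-1}\,,\\
\av{(B_l')^3}\prec N^{-1}\,,\qquad\av{(B_l')^4}-2q_{ll}^2\prec N^{-1}\,.\label{gaussian moments}
\end{gather}

\subsection{The edge}

We use the parameters~\eqref{edge parameters}. For $|x|\le x_*$ and $|s_{lj}|\le N^\delta$ define
\begin{align*}
\caN_l(x)&:=\frac1\pi\int_x^{x_*}\im\Tr\big(W+\tau B_l-L(B_l)-y-\ii\eta\big)^{-1}\dd y\,,\\
\Phi_s(W,\bB)&:=\prod_{l\le k}\prod_{j\le J}K\big(\caN_l(N^{-2/3}s_{lj})-j\big)\,.
\end{align*}
This smoothing of the distribution function is taken from~\cite{EYY}.

\begin{lemma}\label{lem smoothing}
For large $N$,
\begin{align*}
\p(\ze(W,\bB)\le s-N^{-\delta})-N^{-1}\le\E\Phi_s(W,\bB)\le\p(\ze(W,\bB)\le s+N^{-\delta})+N^{-1}\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $\ell=N^{-2/3-\delta}$ and $y_j=\lambda_j(W+\tau B_l)-L(B_l)$. Then $\caN_l(x)=\sum_jg(y_j)$, where $g$ is the convolution of $\mathbf 1_{[x,x_*]}$ with the Poisson kernel of width $\eta$.

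By Lemma~\ref{lem edge law}, with high probability all $y_j\le x_*/2$, and $O(N^{3\delta/2})$ of them exceed $-2x_*$. For those, $g(y_j)$ differs from the indicator by $O(\eta/\ell)=O(N^{-3\delta})$ unless $|y_j-x|<\ell$. The others contribute at most $Cx_*\eta\sum_jy_j^{-2}=O(N^{-3\delta})$ in total. Thus
\begin{align*}
\#\{j:y_j\ge x+\ell\}-o(1)\le\caN_l(x)\le\#\{j:y_j>x-\ell\}+o(1)\,,
\end{align*}
and the claim follows from the choice of $K$.
\end{proof}

\begin{proposition}[Change of the entries]\label{prop entries}
$\E\Phi_s(W,\bB)-\E\Phi_s(V,\bB)\prec N^{-1/6+8\delta}$.
\end{proposition}

\begin{proposition}[Change of the perturbations]\label{prop perturbations}
Let $\bB$ and $\bB'$ be deterministic families satisfying Assumption~\ref{ass B} and, for all $l,l'$,
\begin{align}\label{same gram}
|\av{B_lB_{l'}}-\av{B_l'B_{l'}'}|+|\av{B_lB_{l'}'}|\le N^{-1/2}\,.
\end{align}
Then $\E\Phi_s(V,\bB)-\E\Phi_s(V,\bB')\prec N^{-1/6+12\delta}$.
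\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm edge}]
Condition on $(\Gamma_l)$. By~\eqref{gaussian sample}, condition~\eqref{same gram} holds with high probability. The two propositions then give $|\E\Phi_s(W,\bB)-\E\Phi_s(V,\bB')|\le N^{-\delta}$, uniformly in $s$.

By Lemma~\ref{lem smoothing}, the distribution functions of $\ze(W,\bB)$ and $\ze(V,\bB')$ agree up to a shift $2N^{-\delta}$ of the argument and an error $2N^{-\delta}$. Thresholds outside $[-N^\delta/2,N^\delta/2]$ may first be truncated to this interval, since both vectors are $\caO(1)$. Finally,~\eqref{edge expansion},~\eqref{gaussian sample} and~\eqref{gaussian moments} show that
\begin{align*}
L(B_l')=2(1+\tau^2q_{ll})^{1/2}+\caO(\tau^5)\,.
\end{align*}
Hence $\ze(V,\bB')-\widehat\zeta^{\,\mathrm e}\prec N^{-1/6}$, and the theorem holds with $c=\delta/2$.
\end{proof}

\subsection{The bulk}

Define $\theta_0$, $n$ and $m$ by
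\begin{align}\label{bulk parameters}
\sin^2\theta_0=N^{-11/20}\,,\qquad n=\lfloor N^{1/100}\rfloor\,,\qquad m=\lfloor N^{1/2000}\rfloor\,.
\end{align}
If the rows of a symmetric matrix $A$ are indexed by an interval of integers, we label its eigenvalues $\lambda_{[j]}(A)$ increasingly by the same interval.

Let $\widehat D=\diag\big(N(\lambda_{i+j}(V)-\lambda_i(V))\big)_{|j|\le m}$. Let $Z_1,\dots,Z_k$ be jointly Gaussian centered symmetric matrices of the same size, independent of $\widehat D$, with
\begin{align}\label{Z covariance}
\E(Z_l)_{jj'}(Z_{l'})_{pp'}=q_{ll'}(\delta_{jp}\delta_{j'p'}+\delta_{jp'}\delta_{j'p})\,.
\end{align}
The window model is the vector
\begin{align*}
\zeta^{\mathrm w}_{lj}(q):=\lambda_{[j]}(\widehat D+Z_l)+\tfrac12q_{ll}\gamma_i\,,\qquad\qquad(l\le k,\ |j|\le J)\,.
\end{align*}
In the next two propositions, $\|F\|_{C^4}\le1$.

\begin{proposition}[Addition of a Gaussian component]\label{prop component}
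\begin{align*}
\E F(\zb(W,\bB))-\E F(\zb(W_{\theta_0},\bB))\prec N^{-1/500}\,.
\end{align*}
\end{proposition}

\begin{proposition}[Reduction to the window model]\label{prop window}
\begin{align*}
\E F(\zb(W_{\theta_0},\bB))-\E F(\zeta^{\mathrm w}(q))\prec m^{-1/2}\,.
\end{align*}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm bulk}]
The two propositions give
\begin{align*}
\E F(\zb(W,\bB))=\E F(\zeta^{\mathrm w}(q))+\caO(m^{-1/2})\,.
\end{align*}
Conditionally on $(\Gamma_l)$, the same holds for $(V,\bB')$, with the Gram matrix $q'$ of $\bB'$ in place of $q$. By~\eqref{gaussian sample}, $\zb(V,\bB')-\widehat\zeta^{\,\mathrm b}\prec N^{-1/2}$ and
\begin{align*}
\|q^{1/2}-(q')^{1/2}\|\le\|q-q'\|^{1/2}\prec N^{-1/2}\,.
\end{align*}
Hence $\zeta^{\mathrm w}(q)$ and $\zeta^{\mathrm w}(q')$ can be coupled within $\caO(mN^{-1/2})$. The theorem holds with $c=10^{-4}$.
\end{proof}

\section{Green Function Flow at the Edge}

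\subsection{Preliminaries}

We use the parameters~\eqref{edge parameters}. Let $\nu=(l,x)$ range over the finitely many pairs for which $x$ is $x_*$ or one of the $N^{-2/3}s_{lj}$. Set
\begin{align*}
z_\nu:=L(B_l)+x+\ii\eta\,,\qquad G_\nu:=(W+\tau B_l-z_\nu)^{-1}\,,\qquad X_\nu:=\im\Tr\log(W+\tau B_l-z_\nu)\,.
\end{align*}
Then $\pi\caN_l(x)=X_{(l,x)}-X_{(l,x_*)}$. So $\Phi_s=F((X_\nu)_\nu)$ for a real function $F$ with bounded derivatives, which we denote by $F_\nu$, $F_{\nu\nu'}$ and so on. We write $\nu'=(l',x')$, and $M_l$ for the matrix $M$ associated with $B_l$.

\subsection{Proof of Proposition~\ref{prop entries}}

We apply~\eqref{flow} to $\Phi_s(W_\theta,\bB)$. For $r\ge1$,
\begin{align*}
\partial_{ab}^rX_\nu=(-1)^{r-1}(r-1)!\,\im\Tr(G_\nu\Delta^{ab})^r\prec\Psi\,,
\end{align*}
by~\eqref{edge law} and because $M_l$ is real. By~\eqref{woodbury}, this bound survives the replacement of one entry, so we may take $\Lambda=\Psi$. Moreover,
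\begin{align*}
\partial_{ab}^3\Phi_s=\sum_\nu F_\nu\,\partial_{ab}^3X_\nu+\caO(\Psi^2)\,.
\end{align*}
The terms $a=b$ in~\eqref{flow} contribute $\caO(N^{-1/2}\Psi)$. For $a\ne b$, dropping the indices $\nu$ and $l$,
\begin{align*}
\Tr(G\Delta^{ab})^3=2G_{ab}^3+6G_{ab}G_{aa}G_{bb}\,.
\end{align*}
We sum the imaginary part of the right side over all $a,b$; including $a=b$ costs $\caO(N\Psi)$. Insert $G=M+\Xi$. Terms without $\Xi$ are real, and terms with at least two factors $\Xi$ sum to $\caO(N^2\Psi^2)$. With $v=(M_{aa})_a$, the linear terms are multiples of
\begin{align*}
v^T\Xi v\,,\qquad\sum_{a,b}M_{ab}^2\Xi_{ab}\,,\qquad\sum_a\Xi_{aa}(Mv)_a\,.
\end{align*}
Each is $\caO(N\Psi)$ by~\eqref{edge law}. Since $F_\nu$ and $\kappa_{ab}$ do not depend on the pair $a<b$, we obtain
\begin{align*}
\frac{\dd}{\dd\theta}\E\Phi_s(W_\theta,\bB)\prec N^{1/2}\Psi^2=N^{-1/6+8\delta}\,.
\end{align*}
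Integration over $[0,\pi/2]$ completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop perturbations}}

Now $W=V$. We interpolate by $B_l(\theta)=\cos\theta\,B_l+\sin\theta\,B_l'$, omit the argument $\theta$, and denote $\theta$-derivatives by a dot. Condition~\eqref{same gram} gives the sum rule
\begin{align}\label{sum rule}
\av{\dot B_lB_{l'}}+\av{B_l\dot B_{l'}}=O(N^{-1/2})\,.
\end{align}
By~\eqref{edge}, the edge $L(B_l)$ moves with velocity $\tau\av{M_l^2\dot B_l}$. Therefore
\begin{align}\label{edge derivative}
\frac{\dd}{\dd\theta}\E\Phi_s=\tau\sum_\nu\im\E\,[F_\nu\Tr G_\nu A_l]\,,\qquad A_l:=\dot B_l-\av{M_l^2\dot B_l}\,.
\end{align}
From~\eqref{M facts}, the identity $\av{\dot B_l}=0$ and~\eqref{sum rule} with $l=l'$, we find $A_l=\dot B_l+O(\tau^2)$ and
\begin{align}\label{coefficients}
\av{M_l^2A_l}=0\,,\qquad\av{M_l^3A_l}=O(\tau^2)\,,\qquad\av{M_lA_lM_lM_{l'}}=-\tau\av{\dot B_lB_{l'}}+O(\tau^2)\,.
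\end{align}
Note that $\tau^2\le\Psi$. We will compute the imaginary part of the expectation in~\eqref{edge derivative} up to $\caO(N\Psi^3)$, where $N\Psi^3=N^{12\delta}$.

\smallskip
\emph{Step 1: a priori bounds.} Let $G,G',G''$ be any of the $G_\nu$ or their complex conjugates. Let $z,\omega,M$ be the data belonging to $G$, and use primes for those of $G'$. For a bounded deterministic matrix $A$,~\eqref{edge law} and a singular value decomposition of $A$ give $\av{(G-M)A}\prec\Psi$. Hence $\av{GG^*}=|\im\av G|/\eta\prec N\Psi^2$. With the Cauchy-Schwarz inequality and $\|G\|\le N\Psi$,
\begin{align}\label{ward}
\av{G'GA}\prec N\Psi^2\,,\qquad N^{-1}\av{G''G'GA}\prec N\Psi^3\,.
\end{align}
By~\eqref{M facts}, we also have $\Theta:=z+\av G-\omega\prec\Psi$. The definition of $G$ can be rewritten as
\begin{align}\label{dyson}
G=M+\Theta MG-M(V+\av G)G\,.
\end{align}

\emph{Step 2: two identities.} For a smooth scalar function $f$ of $V$, let $\nabla f$ be the symmetric matrix with $\dd f=\Tr(\nabla f\,\dd V)$. For example,
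\begin{align*}
\nabla F_\nu=\sum_{\nu'}F_{\nu\nu'}\im G_{\nu'}\,,\qquad\nabla\Theta=-N^{-1}G^2\,.
\end{align*}
Gaussian integration by parts gives
\begin{align*}
\E[f\Tr(V+\av G)GAM]=-\E[f\av{G^2AM}]+2\E\av{\nabla f\,GAM}\,.
\end{align*}
Together with~\eqref{dyson}, this is the exact identity
\begin{align}\label{identity one}
\E[f\Tr GA]=\E\big[f\big(\Tr AM+\Theta\Tr GAM+\av{G^2AM}\big)\big]-2\E\av{\nabla f\,GAM}\,.
\end{align}
Applying~\eqref{dyson} to $G'$ and integrating by parts in the same way, we get
\begin{align*}
\E[f\av{G'GA}]&=\E\big[f\big(\av{M'GA}+\Theta'\av{G'GAM'}+\av{G'G}\av{GAM'}\big)\big]\\
&\quad+N^{-1}\E\big[f\av{(G'+G)G'GAM'}-2\av{\nabla f\,G'GAM'}\big]\,.
\end{align*}
If $f$ is a partial derivative of $F$, the bounds of Step 1 reduce this to
\begin{align}\label{identity two}
\E[f\av{G'GA}]=\av{MAM'}\,\E[f\av{G'G}]+\caO(N\Psi^3)\,.
\end{align}

\emph{Step 3: evaluation.} We use~\eqref{identity one} with $f=F_\nu$, $G=G_\nu$, $M=M_l$ and $A=A_l$, and treat its four terms in turn.

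The first term is real, so it does not contribute to~\eqref{edge derivative}.

For the second term we apply~\eqref{identity one} again, with $f\Theta$ and $AM$ in place of $f$ and $A$. Since $\Tr AM^2=0$,~\eqref{ward} gives
\begin{align*}
\E[f\Theta\Tr GAM]=\E[f\Theta^2\Tr GAM^2]+\caO(N\Psi^3)\,.
\end{align*}
By~\eqref{coefficients}, $\av{GAM^2}=\av{M^3A}+\caO(\Psi)=\caO(\Psi)$. So the second term is $\caO(N\Psi^3)$.

By~\eqref{identity two}, the third term equals $\av{M^3A}\E[f\av{G^2}]+\caO(N\Psi^3)$, which is also $\caO(N\Psi^3)$.

For the fourth term we apply~\eqref{identity two} with $G'=G_{\nu'}$ and with its complex conjugate. Both have $M'=M_{l'}$. By~\eqref{coefficients} the result is
\begin{align*}
2\tau\sum_{\nu'}\av{\dot B_lB_{l'}}\,\E\big[F_{\nu\nu'}\av{(\im G_{\nu'})G_\nu}\big]+\caO(N\Psi^3)\,.
\end{align*}

\emph{Step 4: cancellation.} We have shown that
\begin{align*}
\frac{\dd}{\dd\theta}\E\Phi_s=2\tau^2\sum_{\nu,\nu'}\av{\dot B_lB_{l'}}\,\E\big[F_{\nu\nu'}\av{\im G_{\nu'}\im G_\nu}\big]+\caO(\tau N\Psi^3)\,.
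\end{align*}
The individual summands need not be small. However, the expectation is symmetric in $\nu$ and $\nu'$, so only the symmetric part of $\av{\dot B_lB_{l'}}$ contributes. By~\eqref{sum rule} and~\eqref{ward}, the first term on the right is $\caO(\tau^2N^{1/2}\Psi^2)$. Hence the derivative is $\caO(N^{-1/6+12\delta})$, and we integrate over $[0,\pi/2]$.\qed

\section{Reduction to a Spectral Window in the Bulk}

\subsection{Preliminaries}

Fix $i\in[\alpha N,(1-\alpha)N]$ and recall~\eqref{bulk parameters}. Consider a Wigner matrix $W$ with eigenvalues $\lambda=(\lambda_j)$ and orthogonal eigenvector matrix $U$. We give the columns of $U$ independent uniform signs, and we index the column belonging to $\lambda_{i+j}$ by $j\in[1-i,N-i]$. Set
\begin{align*}
d_j:=N(\lambda_{i+j}-\lambda_i)\,,\qquad D:=\diag(d_j)\,,\qquad Y_l:=\sqrt N\,U^TB_lU\,.
\end{align*}
Then $\zb_{lj}(W,\bB)=\lambda_{[j]}(D+Y_l)$. For $r\ge1$, let $A^{(r)}$ denote the block of a matrix $A$ with indices $|j|\le r$, and let $\Omega_r:=\diag(|j|+r)$. We write $n_*=2n+1$.

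The first lemma collects the consequences of the local laws.

\begin{lemma}\label{lem a priori}
For every Wigner matrix the following hold.
\begin{itemize}
\item[$i$.] $|j|\prec|d_j|+1$ and $|d_j|\prec|j|+1$ for all $j$. For $r\in\{m,n\}$,
\begin{align*}
\sum_{|j|>r}d_j^{-1}=-\gamma_i/2+\caO(1/r)\,.
\end{align*}
\item[$ii$.] $\|Y_l^{(r)}\|\prec\sqrt r$ for all $r\ge1$.
\item[$iii$.] We have
\begin{gather*}
\frac{\Tr Y_l^{(n)}}{n_*}\prec n^{-1/3}\,,\qquad\frac{\Tr Y_l^{(n)}Y_{l'}^{(n)}}{n_*^2}=q_{ll'}+\caO(n^{-1/2})\,,\\
\frac1{n_*}\sum_{|j|\le n}\sum_{|p|>n}\frac{(Y_l)_{jp}^2}{d_p}=-\frac{q_{ll}\gamma_i}2+\caO(n^{-1/2})\,.
\end{gather*}
\end{itemize}
\end{lemma}

The second lemma is deterministic. It removes the levels outside the window $|j|\le m$.

\begin{lemma}\label{lem schur}
Let $\xi\ge\max(100,\log N)$. Let $(d_j)$ be nondecreasing with $d_0=0$, and let $Y$ be symmetric. Assume that, for all $j$ and all $r\ge1$,
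\begin{align}\label{hyp one}
|j|/\xi-1\le|d_j|\le\xi(|j|+1)\,,\qquad\|Y^{(r)}\|\le\xi\sqrt r\,.
\end{align}
\begin{itemize}
\item[$i$.] For all $r\ge1$,
\begin{align}\label{relative}
\|\Omega_r^{-1/2}Y\Omega_r^{-1/2}\|\le\xi^3r^{-1/2}\,.
\end{align}
Moreover, $|\lambda_{[j]}(D+Y)|\ge|j|/(2\xi)-2\xi^8$ for all $j$, and $|\lambda_{[j]}(D+Y)|\le3\xi^8$ for $|j|\le\xi$.
\item[$ii$.] Suppose also that $m\ge\xi^{50}$ and that, for some $|\beta|\le\xi$,
\begin{align}\label{hyp two}
\Big|\sum_{|p|>m}\frac{Y_{jp}Y_{pj'}}{d_p}+\beta\delta_{jj'}\Big|\le\xi m^{-1/2}\,,\qquad\qquad(|j|,|j'|\le m)\,.
\end{align}
Then, for $|j|\le\xi$,
\begin{align*}
|\lambda_{[j]}(D+Y)-\lambda_{[j]}(D^{(m)}+Y^{(m)})-\beta|\le\xi^{25}m^{-1/2}\,.
\end{align*}
\end{itemize}
\end{lemma}

By Lemma~\ref{lem a priori}, condition~\eqref{hyp one} holds with high probability for $Y=Y_l$ and $\xi=N^\epsilon$, for every $\epsilon>0$.

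The third lemma supplies the randomness that the perturbations lack. We regard $O\in\mathrm O(n_*)$ as an $N\times N$ matrix that acts as the identity on the indices $|j|>n$.

\begin{lemma}[Local rotation invariance]\label{lem rotation}
Let $(\lambda,U)$ be the spectral data of $W_{\theta_0}$, and let $O$ be an independent Haar distributed element of $\mathrm O(n_*)$. The total variation distance between the laws of $(\lambda,U)$ and $(\lambda,UO)$ is $\caO(N^{-1/100})$.
\end{lemma}

\subsection{Proof of Proposition~\ref{prop window}}

We work with $W_{\theta_0}$. Replacing $U$ by $UO$ replaces $Y_l$ by $\widetilde Y_l:=O^TY_lO$. In Steps 1 and 2 we condition on $(\lambda,U)$ and assume the bounds of Lemma~\ref{lem a priori}.

We need one concentration bound. Let $O_1$ be Haar distributed in $\mathrm O(\nu)$ with $\nu\ge n$. For a deterministic symmetric matrix $A$ and deterministic vectors $x,y$,
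\begin{align}\label{haar}
x^TO_1^TAO_1y-\frac{\Tr A}\nu\,x^Ty\prec\frac{\|A\|_\HS}\nu\,\|x\|\|y\|\,.
\end{align}
For $x=y$ this is the Hanson-Wright inequality~\cite{RV} applied to $A-\nu^{-1}\Tr A$. The general case follows by polarization.

\smallskip
\emph{Step 1: the levels outside the window.} We check~\eqref{hyp two} for $\widetilde Y_l$, with $\beta=q_{ll}\gamma_i/2$. The terms $|p|>n$ sum to $(O^TSO)_{jj'}$, where $S$ is the $n_*\times n_*$ matrix
\begin{align*}
S_{jj'}=\sum_{|p|>n}(Y_l)_{jp}(Y_l)_{pj'}/d_p\,.
\end{align*}
By~\eqref{relative} with $r=n$, we have $\|S\|\prec1$. So~\eqref{haar} and Lemma~\ref{lem a priori}.$iii$ give
\begin{align*}
(O^TSO)_{jj'}=-\beta\delta_{jj'}+\caO(n^{-1/2})\,.
\end{align*}

For the terms $m<|p|\le n$, condition also on the columns $o_j$, $|j|\le m$, of $O$. The other columns form a uniformly distributed orthonormal basis of the orthogonal complement. We apply~\eqref{haar} in this complement, with $A=\diag(1/d_p)_{m<|p|\le n}$ and with $x,y$ the projections of $Y_l^{(n)}o_j$ and $Y_l^{(n)}o_{j'}$. Lemma~\ref{lem a priori} gives
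\begin{align*}
\|x\|\|y\|\prec n\,,\qquad\Tr A\prec m^{-1}\,,\qquad\|A\|_\HS\prec m^{-1/2}\,.
\end{align*}
So these terms sum to $\caO(m^{-1/2})$.

\smallskip
\emph{Step 2: the central block.} Let $g$ be an $n_*\times(2m+1)$ standard Gaussian matrix with columns $g_j$. The columns $(o_j)_{|j|\le m}$ can be realized as $g(g^Tg)^{-1/2}$. Then
\begin{align*}
\widetilde Y_l^{(m)}=T^{-1/2}\,\frac{g^TY_l^{(n)}g}{n_*}\,T^{-1/2}\,,\qquad T:=\frac{g^Tg}{n_*}\,.
\end{align*}
We have $\|T-1\|\prec mn^{-1/2}$. The middle factor has entries $\caO(1)$, and its mean has norm $\caO(n^{-1/3})$. Hence, up to $\caO(n^{-1/3})$ in norm, $\widetilde Y_l^{(m)}$ equals the centered middle factor.

Let $X=(X_\mu)$ be the vector of the $O(m^2)$ entries of these centered matrices, $l\le k$. Let $Z$ be the corresponding vector of entries of the $Z_l$, with covariance matrix $\Sigma$ given by~\eqref{Z covariance}. Each $X_\mu$ is a centered Gaussian quadratic form, so $\E X_\mu\varphi=\frac12\E\,\nabla X_\mu\cdot\nabla\varphi$ for smooth $\varphi(g)$. Differentiating $\E f(\sqrt tX+\sqrt{1-t}Z)$ in $t$ gives the standard bound~\cite[Section 6.1]{NP}
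\begin{align}\label{normal approximation}
|\E f(X)-\E f(Z)|\le\frac12\sum_{\mu,\mu'}\|\partial_\mu\partial_{\mu'}f\|_\infty\,\E\Big|\Sigma_{\mu\mu'}-\frac12\nabla X_\mu\cdot\nabla X_{\mu'}\Big|\,.
\end{align}
Here $\frac12\nabla X_\mu\cdot\nabla X_{\mu'}$ is a sum of at most four terms $g_j^TY_l^{(n)}Y_{l'}^{(n)}g_p/(2n_*^2)$. By Lemma~\ref{lem a priori}, its mean is $\Sigma_{\mu\mu'}+\caO(n^{-1/2})$ and its standard deviation is at most
\begin{align*}
Cn^{-2}\|Y_l^{(n)}Y_{l'}^{(n)}\|_\HS\prec n^{-1/2}\,.
\end{align*}
If $f$ only has a bounded Lipschitz constant, we first convolve it with a Gaussian of width $\sigma$. Then~\eqref{normal approximation} bounds $|\E f(X)-\E f(Z)|$ by $\caO(\sigma m+m^4n^{-1/2}/\sigma)$. The best $\sigma$ gives $\caO(m^{5/2}n^{-1/4})=\caO(n^{-1/8})$.

\smallskip
\emph{Step 3: conclusion.} Take $\xi=N^\epsilon$ with $\epsilon$ small. By Step 1 and Lemma~\ref{lem rotation}, the unrotated matrices $Y_l$ satisfy~\eqref{hyp two} with probability $1-\caO(N^{-1/100})$. Lemma~\ref{lem schur} therefore gives
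\begin{align*}
\E F(\zb(W_{\theta_0},\bB))=\E F\Big(\big(\lambda_{[j]}(D^{(m)}+Y_l^{(m)})+\tfrac12q_{ll}\gamma_i\big)_{l,j}\Big)+\caO(m^{-1/2})\,.
\end{align*}
We make three replacements on the right side. Lemma~\ref{lem rotation} replaces $Y_l^{(m)}$ by $\widetilde Y_l^{(m)}$, at a cost $\caO(N^{-1/100})$. Since eigenvalues are $1$-Lipschitz in the operator norm, Step 2 replaces $\widetilde Y_l^{(m)}$ by $Z_l$, independent of $D$, at a cost $\caO(n^{-1/8})$. Lemma~\ref{lem coupling} replaces $D^{(m)}$ by $\widehat D$, at a cost $\caO(mN^{-9/20})$. All three errors are smaller than $m^{-1/2}$.\qed

\subsection{Proof of Proposition~\ref{prop component}}

We use regularized eigenvalues, as in~\cite{LLM}. In this subsection,
\begin{align*}
\delta=\tfrac1{500}\,,\qquad\ell=N^{-1-\delta}\,,\qquad\eta=N^{-1-3\delta}\,,\qquad E_\pm=\gamma_i\pm N^{-1+\delta}\,.
\end{align*}
Let $H=W_\theta+N^{-1/2}B$, where $B$ is zero or one of the $B_l$. Let $G$ be its resolvent, let $D$ and $Y$ be the matrices associated with $W_\theta$ and $B$, and let $E\in[E_-,E_+]$.

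We first bound the entries of $G$. Put $\eta_0=N^{-1+2\delta}$ and $\zeta=N(E+\ii\eta_0-\lambda_i(W_\theta))$. Then $|j|+N^{2\delta}\prec|d_j-\zeta|$, so~\eqref{relative} gives
\begin{align*}
\big\||D-\zeta|^{-1/2}Y|D-\zeta|^{-1/2}\big\|\prec N^{-\delta}\,.
\end{align*}
A Neumann series and the bound $\|u_j\|_\infty\prec N^{-1/2}$ yield, with high probability,
\begin{align*}
|G_{ab}(E+\ii\eta_0)|\le2N\max_{a'}\sum_j\frac{U_{a'j}^2}{|d_j-\zeta|}\prec1\,.
\end{align*}
By the spectral decomposition of $H$,
\begin{align*}
|G_{ab}(E+\ii\eta)-G_{ab}(E+\ii\eta_0)|\le\frac{\eta_0}\eta\max_{a'}\im G_{a'a'}(E+\ii\eta_0)\,.
\end{align*}
Hence $G_{ab}(E+\ii\eta)\prec N^{5\delta}$, simultaneously for all $E\in[E_-,E_+]$.

For $|p-i|\le J$ define
\begin{align*}
\caN(E):=\sum_j\Big(\frac12+\frac1\pi\arctan\frac{E-\lambda_j(H)}\eta\Big)\,,\qquad\widetilde\lambda_p:=E_-+\int_{E_-}^{E_+}K(\caN(E)-p)\,\dd E\,.
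\end{align*}
By Lemma~\ref{lem schur}.$i$, we have $\lambda_p(H)-\gamma_i\prec N^{-1}$ and
\begin{align*}
\sum_j\frac\eta{\max(\ell,|\lambda_j(H)-E|)}\prec\frac{N^\delta\eta}\ell+N\eta\prec N^{-\delta}\,.
\end{align*}
So, with high probability, $\caN(E)\le p-1+o(1)$ for $E\le\lambda_p(H)-\ell$ and $\caN(E)\ge p-o(1)$ for $E\ge\lambda_p(H)+\ell$. Therefore $|\widetilde\lambda_p-\lambda_p(H)|\le\ell$.

Let $\Phi$ be obtained from $F(\zb)$ by replacing every eigenvalue with its regularization. This changes the expectation by $O(N^{-\delta})$. Since $\partial_{ab}\caN(E)=-\pi^{-1}\im\Tr G(E+\ii\eta)\Delta^{ab}$, we have $\partial_{ab}^r\Phi\prec N^{6r\delta}$ for $r\le4$. By~\eqref{woodbury}, this persists when one entry is replaced. Now~\eqref{flow} gives
\begin{align*}
\E\Phi(W_{\theta_0})-\E\Phi(W)\prec\theta_0^2N^{1/2+18\delta}+\theta_0N^{24\delta}\prec N^{-\delta}\,,
\end{align*}
which proves the proposition.\qed

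\subsection{Proof of Corollary~\ref{cor curvature}}

Let $c_0$ be the exponent in Theorem~\ref{thm bulk}, and set $u=N^{-c_0/30}$ and $h=u^3$. For the GOE, $\p(\min(d_1,-d_{-1})<2u)\prec u^2$ by~\cite[Corollary B.2]{BEYY}. Theorem~\ref{thm bulk} with $\bB=0$ then shows that, for $W$, $\min(d_1,-d_{-1})\ge u$ with probability $1-\caO(u^2)$.

On this event, $u(|j|+1)\prec|d_j-\zeta|$ for all $j$ and all $|\zeta|=u/2$. By~\eqref{relative} with $r=1$, the matrix $D+xY-\zeta$ is invertible on this circle for all complex $|x|\le N^{-\epsilon}u$, with high probability. So $\varphi(x):=\lambda_{[0]}(D+xY)$ extends analytically to that disc and is bounded there by $u/2$. Cauchy's estimate gives $\varphi'''\prec u^{-2}$ on $[-h,h]$. Hence
\begin{align*}
v=\frac{\varphi(h)-\varphi(-h)}{2h}+\caO(u)\,,\qquad\kappa=\frac{\varphi(h)+\varphi(-h)}{h^2}+\caO(u)\,.
\end{align*}
The same holds in the Gaussian model, conditionally on $V_1$. Now apply Theorem~\ref{thm bulk} to $\bB=(hA,-hA)$ and to $f$ composed with these difference quotients. The resulting error is $O(h^{-8}N^{-c_0})\|f\|_{C^4}=O(u^6)\|f\|_{C^4}$.\qed

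\appendix

\section{Proof of Lemma~\ref{lem a priori}}

\emph{Proof of $i$.} Let $\bar d_j=N(\gamma_{i+j}-\gamma_i)$, so that $c|j|\le|\bar d_j|\le C|j|$. By Lemma~\ref{lem local}, $d_j-\bar d_j\prec1$ for $|j|\le\alpha N/2$, and $d_j-\bar d_j\prec N^{1/3}$ otherwise. This proves the first two bounds. It also allows us to replace $d_j$ by $\bar d_j$ in the sum, at a cost $\caO(1/r)$.

By monotonicity, $\sum_{|j|>r}1/\bar d_j$ differs by $O(1/r)$ from the integral of $\rho_{\mathrm{sc}}(x)/(x-\gamma_i)$ over the complement of $[\gamma_{i-r},\gamma_{i+r}]$. The principal value over this interval is $O(r/N)$, and the principal value over $\R$ is $-\gamma_i/2$.

\smallskip
\emph{Proof of $ii$.} For $r\ge\alpha N/2$ use $\|Y_l\|\le C_0\sqrt N$. Since $\|Y_l^{(r)}\|$ is nondecreasing in $r$, it remains to treat $N^\epsilon\le r\le\alpha N/2$. Let $\eta=r/N$ and $G=G(\gamma_i+\ii\eta)$. By rigidity, with high probability $\eta\im G\ge c$ on the span of the eigenvectors with $|j|\le r$. Hence, by Lemma~\ref{lem multi},
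\begin{align*}
\|Y_l^{(r)}\|^{2p}\le C_pN^p\eta^{2p}\Tr\big((\im G)B_l\big)^{2p}\prec r^{p+1}\,.
\end{align*}
As $p$ is arbitrary, the claim follows.

\smallskip
\emph{Proof of $iii$.} Put $Q_{jp}=(Y_l)_{jp}(Y_{l'})_{jp}-q_{ll'}$. By Lemma~\ref{lem multi}, all entries of $Y_l$ and $Q$ are $\caO(1)$. Let $\sqrt n\le y\le n$. Let $\zeta,\zeta'$ have real parts in $[-n^3,n^3]$ and imaginary parts of modulus in $[y,n]$. Denote by $G,G'$ the resolvents at $\lambda_i+\zeta/N$ and $\lambda_i+\zeta'/N$. Lemmas~\ref{lem local} and~\ref{lem multi} give
\begin{align}
\sum_j\frac{(Y_l)_{jj}}{d_j-\zeta}&=\sqrt N\av{GB_l}\prec y^{-1/2}\,,\label{one G}\\
\sum_{j,p}\frac{Q_{jp}}{(d_j-\zeta)(d_p-\zeta')}&=\av{GB_lG'B_{l'}}-q_{ll'}\av G\av{G'}\prec y^{-1}\,.\label{two G}
\end{align}
For an integer interval $I=[j_1,j_2]\subset[-n^2,n^2]$, let
\begin{align*}
\chi_I(j):=\frac1\pi\int_{d_{j_1}}^{d_{j_2}}\im\frac1{d_j-x-\ii y}\,\dd x\,.
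\end{align*}
The range of integration has length $\caO(|I|)$. The difference $|\chi_I(j)-\mathbf 1_I(j)|$ is at most $Cy/(y+t)$, where $t$ is the distance from $d_j$ to $\{d_{j_1},d_{j_2}\}$. So rigidity gives $\sum_j|\chi_I(j)-\mathbf 1_I(j)|\prec y$.

Take $I=[-n,n]$. Then~\eqref{one G} gives $\Tr Y_l^{(n)}\prec y+ny^{-1/2}$, and $y=n^{2/3}$ proves the first claim. With $y=\sqrt n$,~\eqref{two G} gives, for every integer interval $I'\subset[-n^2,n^2]$,
\begin{align}\label{block sums}
\sum_{j\in I}\sum_{p\in I'}Q_{jp}\prec\sqrt n\,(n+|I'|)\,,\qquad\sum_{j\in I}\sum_p\frac{Q_{jp}}{d_p-\ii n}\prec\sqrt n\,.
\end{align}
For the second bound we used $\sum_p|d_p-\ii n|^{-1}\prec1$. The choice $I'=I$ proves the second claim.

For the third claim take $l=l'$ and write $\mathbf 1(|p|>n)/d_p=\re(d_p-\ii n)^{-1}+h_p$, where
\begin{align*}
h_p=-\frac{d_p}{d_p^2+n^2}\quad(|p|\le n)\,,\qquad\qquad h_p=\frac{n^2}{d_p(d_p^2+n^2)}\quad(|p|>n)\,.
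\end{align*}
We have $\sum_{|p|>n^2}|h_p|\prec n^{-2}$. On $[-n,n]$, the supremum and the total variation of $h$ are $O(1/n)$. On each dyadic block $r<\pm p\le2r$ with $r\ge n$, they are $\caO(1/r)$. Summation by parts on each block inside $[-n^2,n^2]$, together with~\eqref{block sums}, gives
\begin{align*}
\sum_{|j|\le n}\sum_{|p|>n}Q_{jp}/d_p\prec\sqrt n\,.
\end{align*}
The claim now follows from part $i$.\qed

\section{Proof of Lemma~\ref{lem schur}}

\emph{Proof of $i$.} Split the indices into the set $|j|\le r$, labelled $t=0$, and the sets $2^{t-1}r<|j|\le2^tr$, labelled $t\ge1$. At most $2\xi$ of them are nonempty. By~\eqref{hyp one}, the $(t,t')$ block of $\Omega_r^{-1/2}Y\Omega_r^{-1/2}$ has norm at most $2\xi\,2^{-\min(t,t')/2}r^{-1/2}$. Summing over $t$ and $t'$ proves~\eqref{relative}.

Put $\Omega:=\Omega_{\xi^{10}}$. Then~\eqref{relative} reads $\pm Y\le\xi^{-2}\Omega$. For $|t|\le\xi^{-2}$ we thus have $\pm(Y+t\Omega_1)\le2\xi^{-2}\Omega$. The min-max principle gives
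\begin{align}\label{minmax}
\min_{p\ge j}\big(d_p-2\xi^{-2}\Omega_{pp}\big)\le\lambda_{[j]}(D+Y+t\Omega_1)\le\max_{p\le j}\big(d_p+2\xi^{-2}\Omega_{pp}\big)\,,
\end{align}
and the factors $2$ may be dropped when $t=0$. With~\eqref{hyp one}, this proves both eigenvalue bounds.

\smallskip
\emph{Proof of $ii$.} Set $A(t):=(D+Y+t\Omega_1)^{(m)}$. We first show that
\begin{align}\label{stability}
|\lambda_{[j]}(A(t))-\lambda_{[j]}(A(0))|\le4\xi^{10}|t|\,,\qquad\qquad(|j|\le\xi,\ |t|\le\xi^{-2})\,.
\end{align}
The bound~\eqref{minmax} holds for $A(t)$ too, so $\mu:=\lambda_{[j]}(A(t))$ satisfies $|\mu|\le3\xi^8$. Let $v$ be a corresponding unit eigenvector, extended by zero. For $\xi^{10}<|p|\le m$, we have
\begin{align*}
|d_p+t(|p|+1)-\mu|\ge\frac{|p|}{2\xi}\ge\frac{\Omega_{pp}}{4\xi}\,.
\end{align*}
For these $p$ the eigenvalue equation gives $\Omega_{pp}|v_p|\le4\xi|(Yv)_p|$. Hence
\begin{align*}
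\|\Omega^{1/2}v\|\le\sqrt2\,\xi^5+4\xi\|\Omega^{-1/2}Yv\|\le\sqrt2\,\xi^5+4\xi^{-1}\|\Omega^{1/2}v\|\,.
\end{align*}
So $v^T\Omega_1v\le v^T\Omega v\le4\xi^{10}$. The function $t\mapsto\lambda_{[j]}(A(t))$ is piecewise analytic, with derivative $v^T\Omega_1v$ for some such $v$. This proves~\eqref{stability}.

Let $P$ be the projection onto the indices $|j|\le m$, let $\overline P=1-P$, and let $|E|\le\xi^9$. On the range of $\overline P$ we have $|D|\ge\Omega_m/(4\xi)$ and
\begin{align*}
\overline P(D+Y-E)\overline P=|D|^{1/2}(\sgn D+T)|D|^{1/2}\,,\qquad T:=|D|^{-1/2}\overline P(Y-E)\overline P|D|^{-1/2}\,.
\end{align*}
From~\eqref{relative} with $r=m$,
\begin{align*}
\|T\|\le5\xi^4m^{-1/2}\le\tfrac12\,,\qquad\big\||D|^{-1/2}\overline PYP\big\|\le\xi^4\,.
\end{align*}
Thus $\overline P(D+Y-E)\overline P$ is invertible on that range and has the same inertia as $\overline PD\overline P$. Consider the Schur complement
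\begin{align*}
S(E):=A(0)-E-PY\overline P\big(\overline P(D+Y-E)\overline P\big)^{-1}\overline PYP\,.
\end{align*}
By the additivity of inertia, $\lambda_{[j]}(D+Y)<E$ if and only if $\lambda_{[j]}(S(E))<0$.

Replacing the inverse in $S(E)$ by $D^{-1}$ changes $S(E)$ by at most $2\|T\|\xi^8\le\xi^{13}m^{-1/2}$ in norm. By~\eqref{hyp two} and the Cauchy-Schwarz inequality, for $v$ in the range of $P$,
\begin{align*}
|v^T(Y\overline PD^{-1}\overline PY+\beta)v|\le\xi m^{-1/2}\Big(\sum_j|v_j|\Big)^2\le3\xi^2m^{-1/2}\,v^T\Omega_1v\,.
\end{align*}
With $t_0=\xi^{14}m^{-1/2}\le\xi^{-2}$, we conclude that
\begin{align*}
A(-t_0)+\beta-E\le S(E)\le A(t_0)+\beta-E\,.
\end{align*}
The numbers $\lambda_{[j]}(A(\pm t_0))+\beta$ lie inside $(-\xi^9,\xi^9)$. Therefore $\lambda_{[j]}(D+Y)$ lies between them, and~\eqref{stability} completes the proof.\qed

\section{Proof of Lemma~\ref{lem rotation}}

Write $\theta=\theta_0$ and $R=R_{\theta_0}$, and let $\widetilde R:=(U^TRU)^{(n)}$. We first prove
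\begin{align}\label{equipartition}
\E\|\widetilde R\|_\HS^2\prec N^{-3/5}\,.
\end{align}
This is a weak form of the equipartition principle of~\cite{BES}. We give a direct proof, because the variance of our Gaussian summand tends to zero.

\subsection{Proof of~\eqref{equipartition}}

Let $\eta=N^{-4/5}$ and $G=(W_\theta-\gamma_i-\ii\eta)^{-1}$. Set
\begin{align*}
X:=\Tr\big(R(\im G)R(\im G)\big)=\sum_{a,b}R_{ab}\big((\im G)R(\im G)\big)_{ab}\ge0\,.
\end{align*}
With high probability $|\lambda_{i+j}-\gamma_i|\le\eta$ for $|j|\le n$, and then $\|\widetilde R\|_\HS^2\le4\eta^2X$. So it suffices to show that $\E X\prec N$.

Below, $G_1$ and $G_2$ denote $G$ or $G^*$, and $S$ denotes any of the four matrices $G_1RG_2$. The entries of $G$ are $\caO(1)$. Since $GG^*=\im G/\eta$,
\begin{align}\label{S norm}
\|S\|_\HS=N^{4/5}\sqrt X\,.
\end{align}

Fix $a,b$ and write $R=R^0+R_{ab}\Delta^{ab}$. The part $R_{ab}\Delta^{ab}$ contributes $\caO(1/N)$ to the $(a,b)$ summand of $X$, hence $\caO(N)$ in total. To the other part we apply~\eqref{taylor}, with $f=((\im G)R^0(\im G))_{ab}$ viewed as a function of $(W_\theta)_{ab}$. By~\eqref{woodbury},
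\begin{align*}
\sup|f'''|\prec1+\sum_S\big(|S_{aa}|+|S_{ab}|+|S_{ba}|+|S_{bb}|\big)\,.
\end{align*}
So the remainders sum to $\caO(1+N^{-1/2}\E\|S\|_\HS)$. In $f''$ we may replace $R^0$ by $R$, at a total cost $\caO(1)$. Terms with $a=b$ may be added or removed at a cost $\caO(N^{-1}\E\|S\|_\HS)$.

It remains to bound $N^{-3/2}$ times the sum over $a,b$ of the $(a,b)$ entries of
\begin{align*}
G_1\Delta^{ab}G_1\Delta^{ab}S\,,\qquad G_1\Delta^{ab}S\Delta^{ab}G_2\,,\qquad S\Delta^{ab}G_2\Delta^{ab}G_2\,.
\end{align*}
Each such entry is a sum of products of three matrix entries, in which $a$ and $b$ each occur three times as an index. Products containing an off-diagonal entry of $S$ contribute $\caO(N^{-1/2}\|S\|_\HS)$. Up to exchanging $a$ and $b$, every other product has the form $S_{aa}(G_1)_{ab}(G_2)_{bb}$.

Let $v=((G_2)_{bb})_b$, and let $\mathbf e$ be the vector of ones. By Lemma~\ref{lem local}, the entries of $v$ are within $\caO(N^{-1/10})$ of a common bounded constant, and $\|G_1\mathbf e\|^2=\mathbf e^T(\im G)\mathbf e/\eta\prec N/\eta$. Hence
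\begin{align*}
\|G_1v\|\prec(N/\eta)^{1/2}+\eta^{-1}N^{1/2-1/10}\prec N^{6/5}\,.
\end{align*}
With~\eqref{S norm}, this gives
\begin{align*}
N^{-3/2}\Big|\sum_aS_{aa}(G_1v)_a\Big|\le N^{-3/2}\|S\|_\HS\|G_1v\|\prec N^{1/2}\sqrt X\,.
\end{align*}
Altogether $\E X\prec N+N^{1/2}(\E X)^{1/2}$, so $\E X\prec N$.

\subsection{The density ratio}

Conditionally on $W$, the matrix $W_\theta$ has a density proportional to
\begin{align*}
\exp\Big(-\frac{N\|W_\theta-\cos\theta\,W\|_\HS^2}{4\sin^2\theta}\Big)\,.
\end{align*}
So $(\lambda,U)$ has the conditional density
\begin{align*}
p(\lambda,U)=p_0(\lambda)\exp\Big(\frac{N\cos\theta}{2\sin^2\theta}\Tr\big(WU\diag(\lambda)U^T\big)\Big)
\end{align*}
with respect to the product of Lebesgue and Haar measure, for some function $p_0$. Fix $O\in\mathrm O(n_*)$. The density of $(\lambda,UO)$ is $p(\lambda,UO^T)$, and
\begin{align*}
\mathcal L:=\log\frac{p(\lambda,UO^T)}{p(\lambda,U)}=\frac{\cos\theta}{2\sin^2\theta}\Tr\Big((U^TWU)^{(n)}\big(O^TD^{(n)}O-D^{(n)}\big)\Big)\,.
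\end{align*}
Since $W=\cos\theta\,W_\theta-\sin\theta\,R$, we have
\begin{align*}
(U^TWU)^{(n)}=\cos\theta\,(\lambda_i+D^{(n)}/N)-\sin\theta\,\widetilde R\,.
\end{align*}
The multiple of the identity does not contribute to $\mathcal L$, because $O^TD^{(n)}O-D^{(n)}$ is traceless. As $\|D^{(n)}\|_\HS\prec n^{3/2}$, we obtain, uniformly in $O$,
\begin{align*}
\mathcal L\prec\frac{n^3}{N\sin^2\theta}+\frac{n^{3/2}}{\sin\theta}\|\widetilde R\|_\HS\,.
\end{align*}
After averaging over $W$, the total variation distance is at most $\E(1-\mathrm e^{\mathcal L})_+\le\E\min(1,|\mathcal L|)$. By~\eqref{bulk parameters} and~\eqref{equipartition}, this is
\begin{align*}
\caO\big(N^{3/100-9/20}+N^{3/200+11/40-3/10}\big)=\caO(N^{-1/100})\,.
\end{align*}
Averaging over $O$ completes the proof.\qed

\end{document}
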